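\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\parag}[1]{\vspace{2mm}\noindent{\bf #1} }
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pts}{\mathcal P}
\newcommand{\vars}{\mathcal V}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Incidence Bounds in $\RR^d$ and $\CC^d$ with Bounded-Degree Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Do and Sheffer bounded the number of incidences with $k$-dimensional varieties in $\RR^d$, with no $K_{s,t}$ in the incidence graph, in terms of how these varieties concentrate on varieties of bounded degree.
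Under the same assumptions, we improve every term of their bound that involves a concentration parameter, and we extend the result to $\CC^d$.
We deduce a bound of Guth--Katz type for all $1\le k<d$. When $s=2$, each of its terms is attained up to a factor of $m^\eps$, where $m$ is the number of points.
For real curves we remove this factor. We also extend the two-rich point theorems of Guth--Katz and Guth--Zahl to every dimension.

The main tool is a supermodularity inequality for the \emph{excess} of points on a variety.
Its proof relies on a partitioning theorem in $\CC^d$.
\end{abstract}

\section{Introduction}

Consider a set $\pts$ of $m$ points and a set $\vars$ of $n$ varieties, both in $\RR^d$ or both in $\CC^d$.
We write $I(\pts,\vars)$ for the number of \emph{incidences}, that is, of pairs $(p,V)\in\pts\times\vars$ with $p\in V$.
These pairs are the edges of the \emph{incidence graph}.
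This graph contains no $K_{s,t}$ when no $s$ of the points lie on $t$ common varieties. Throughout, $s\ge2$.

When $d\ge 3$, the number of incidences depends on how many of the varieties cluster on a common variety.
The model result is due to Guth and Katz \cite{GK}: if no plane contains more than $q$ of $n$ lines in $\RR^3$, then these lines have
\[ O\left(m^{1/2}n^{3/4}+m^{2/3}n^{1/3}q^{1/3}+m+n\right) \]
incidences with any $m$ points.
Each term is attained, and the hypothesis concerns only surfaces of bounded degree.
We look for bounds with these two features for varieties of every dimension.

We use the following notation from \cite{DS}. For $1\le k<d$, set
\[ T_{k,d}(m,n)=m^{\frac{sk}{sd-d+k}}n^{\frac{sd-d}{sd-d+k}},\qquad
R_{k,d}=\left\{(k',d')\in\ZZ^2:\ 1\le k'\le k,\ k'<d'\le d,\ \tfrac{k'}{d'}>\tfrac kd\right\}. \]
Suppose that a number $q_{k',d'}\ge1$ is given for each $(k',d')\in R_{k,d}$.
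We say that $\vars$ has \emph{concentration at most $q_{k',d'}$ up to degree $c$} if, for each such pair and each $d'$-dimensional variety $W$ of degree at most $c$, at most $q_{k',d'}$ varieties $V\in\vars$ satisfy $\dim(V\cap W)=k'$.

A sequence $\sigma=((k_0,d_0),\ldots,(k_u,d_u))$ of pairs of positive integers with $(k_0,d_0)=(k,d)$ is \emph{significant} if the $k_j$ are non-increasing, the $d_j$ are decreasing, and the \emph{dimension ratios} $k_j/d_j$ are increasing and smaller than one.
We set $\alpha_\sigma=\frac{sk_u}{sd_u-d_u+k_u}$.
A point is \emph{two-rich} for a set of curves if it lies on at least two of them.
Constants in the $O(\cdot)$-notation may depend on $d,s,t,D$, and $\eps$.
The next theorem collects the results that are closest to ours.

\begin{theorem}\label{th:Known}
Let $\pts$ be a set of $m$ points and let $\vars$ be a set of $n$ irreducible $k$-dimensional varieties of degree at most $D$, both in $\RR^d$. Let $\eps>0$, and let $c$ be sufficiently large in terms of $d,s,t,D,\eps$.

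(a) (Do and Sheffer \cite{DS}) If the incidence graph contains no $K_{s,t}$ and $\vars$ has concentration at most $q_{k',d'}$ up to degree $c$, then
\[ I(\pts,\vars)=O\Bigg(\sum_{\sigma\text{ significant}} m^{\alpha_\sigma+\eps}\prod_{j=0}^u\Big(\frac{n_j}{n_{j+1}}\Big)^{\frac{1-\alpha_\sigma}{1-k_j/d_j}}+m+n\Bigg), \]
where $n_0=n$, $n_{u+1}=1$, and $n_j=q_{k_j,d_j}$ for $1\le j\le u$.

(b) (Walsh \cite{W23}) Let $k=1$. Let $q_j$ be the maximum of $|\{V\in\vars:V\subseteq W\}|/\deg W$ over the $j$-dimensional complex varieties $W$ of \emph{all} degrees. Then $\vars$ has $O\big(n\sum_{j=2}^d q_j^{1/(j-1)}\big)$ two-rich points. If the incidence graph contains no $K_{s,2}$, then
\begin{equation}\label{eq:Curves}
I(\pts,\vars)=O\Bigg(\sum_{j=2}^d m^{\frac{s}{js-j+1}}n^{\frac{(j-1)(s-1)}{js-j+1}}q_j^{\frac{s-1}{js-j+1}}+m+n\Bigg).
\end{equation}

(c) (Guth and Zahl \cite{GZ17}) Let $k=1$ and $d=4$. If $\vars$ has concentration at most $q_{1,2}=n^{1/3+2\eps}$ and $q_{1,3}=n^{2/3+\eps}$ up to degree $c$, then it has $O(n^{4/3+3\eps})$ two-rich points.
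\end{theorem}

Part (a) covers every $k$ and $d$, but it depends weakly on the parameters $q_{k',d'}$, and Do and Sheffer expected that this could be improved.
For lines in $\RR^3$ it gives $m^{2/3}n^{1/2}q^{1/6}$ in place of $m^{2/3}n^{1/3}q^{1/3}$, as does the earlier bound for curves in \cite{SSS}.
With bounded-degree hypotheses, a better dependency was known for curves in dimensions three and four \cite{GK,GZ17,GZ18,SS4,SS3}.
Part (b) has the right dependency, at the price of a hypothesis about varieties of arbitrarily large degree.
Tidor, Yu, and Zakharov \cite{TYZ} extended Walsh's method to higher-dimensional flats and announced further results of this kind. Their hypotheses also involve all degrees, and they describe the difficulties that this causes in applications.

\parag{Our main result.}
We show that the dimension ratios in Theorem \ref{th:Known}(a) can be replaced with the ratios of their increments.
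Given a significant sequence $\sigma$, set $(k_{u+1},d_{u+1})=(0,0)$ and define the \emph{relative dimension ratios}
\[ \theta_j=\frac{k_j-k_{j+1}}{d_j-d_{j+1}}\qquad(0\le j\le u). \]
We say that $\sigma$ is \emph{convex} if $\theta_0<\theta_1<\cdots<\theta_u$. In this case we set
\[ M_\sigma=m^{\alpha_\sigma}\prod_{j=0}^u\Big(\frac{n_j}{n_{j+1}}\Big)^{\frac{1-\alpha_\sigma}{1-\theta_j}}, \]
where from now on $n_0=n$, $n_{u+1}=1$, and $n_j=\min\{n_{j-1},q_{k_j,d_j}\}$ for $1\le j\le u$.

\begin{theorem}\label{th:Main}
For all $k<d$, $s$, $t$, $D$, and $\eps>0$, there is a constant $c$ with the following property.
Let $\pts$ be a set of $m$ points and let $\vars$ be a set of $n$ varieties of dimension at most $k$ and degree at most $D$, both in $\RR^d$ or both in $\CC^d$.
If the incidence graph contains no $K_{s,t}$ and $\vars$ has concentration at most $q_{k',d'}$ up to degree $c$, then
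\[ I(\pts,\vars)=O\Big(m^\eps\sum_{\sigma\text{ convex}}M_\sigma+m+n\Big). \]
\end{theorem}

\parag{Remarks.} (i) The sequence $((k,d))$ gives the leading term $T_{k,d}(m,n)$. \\[1mm]
(ii) In a convex sequence, $k_j/d_j$ is a weighted average of $\theta_j,\ldots,\theta_u$, so $\theta_j<k_j/d_j$ for every $j<u$. Passing to the minima $n_j$ cannot increase a term of Theorem \ref{th:Known}(a). Thus $M_\sigma$ is smaller than the corresponding term of that theorem by a positive power of each of $n_0/n_1,\ldots,n_{u-1}/n_u$. The terms of the non-convex sequences disappear. \\[1mm]
(iii) For example, when $(k,d,s)=(3,5,2)$, the terms
\[ m^{4/5}n^{1/2}q_{2,3}^{1/10}+m^{6/7}n^{5/14}q_{3,4}^{3/14}\quad\text{ become }\quad m^{4/5}n^{2/5}q_{2,3}^{1/5}+m^{6/7}n^{1/7}q_{3,4}^{3/7}. \]
(iv) When $k=d-1$, we obtain the bound of \cite{FPSSZ} for complex hypersurfaces. It was proved for complex hyperplanes in \cite{DS} and for curves in $\CC^2$ in \cite{SSZ}. For recent planar bounds over other fields, see \cite{Lewko,MX}.
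\vspace{2mm}

The bound becomes simpler when the parameters are grouped by the codimension $e=d'-k'$.

\begin{corollary}\label{co:Codim}
In the setting of Theorem \ref{th:Main}, let $Q_{d-k}=n$, and for $1\le e<d-k$ let $Q_e$ be an upper bound for the parameters $q_{k',d'}$ with $d'-k'=e$. Then
\[ I(\pts,\vars)=O\Bigg(m^\eps\sum_{e=1}^{d-k}\Big(m^{sk}\,n^{(s-1)e}\,Q_e^{(s-1)k}\Big)^{\frac1{sk+(s-1)e}}+m+n\Bigg). \]
In particular, if $Q_e\le n^{e/(d-k)}$ for every $e$, then $I(\pts,\vars)=O(m^\eps T_{k,d}(m,n)+m+n)$.
\end{corollary}

Theorem \ref{th:Main} and Corollary \ref{co:Codim} are proved in Section \ref{sec:Upper}.

\parag{Incidences with curves.}
For curves, a different argument removes the $\eps$. It shows that Theorem \ref{th:Known}(b) remains true when only varieties of bounded degree are tested.

\begin{theorem}\label{th:Curves}
For all $d,s,t,D$ there is a constant $c$ with the following property.
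Let $\vars$ be a set of $n$ irreducible curves of degree at most $D$ in $\RR^d$. For $2\le j<d$, assume that no $j$-dimensional variety of degree at most $c$ contains more than $q_j$ of them, and set $q_d=n$.

(a) The bound \eqref{eq:Curves} holds for every set $\pts$ of $m$ points with no $K_{s,t}$ in the incidence graph.

(b) The number of two-rich points is $O\big(n\sum_{j=2}^d q_j^{1/(j-1)}\big)$. This part also holds in $\CC^d$.
\end{theorem}

Thus, when $q_j\le n^{(j-1)/(d-1)}$ for all $j$, there are $O(n^{d/(d-1)})$ two-rich points.
Guth and Zahl \cite{GZ17} left the extension of Theorem \ref{th:Known}(c) to $d\ge5$ open.
The proof is in Section \ref{sec:Curves}.

\parag{Lower bounds.}
Do and Sheffer stated their belief that the term $T_{k,d}(m,n)$ is tight when $s=2$, and proved this for $k=d-1$ up to sub-polynomial factors.
In Section \ref{sec:Lower} we show that every term of Corollary \ref{co:Codim} is attained, for all $k$ and $d$.

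\begin{theorem}\label{th:Lower}
Let $1\le e\le d-k$ and $1\le q\le n$, with $q=n$ if $e=d-k$. Assume that $M=(m^{2k}n^eq^k)^{1/(2k+e)}$ is at least $\max\{m,n\}$.
Then there are $O(m)$ points and $O(n)$ $k$-flats in $\RR^d$ with $\Omega(M)$ incidences and no $K_{2,k+1}$.
Up to any fixed degree, one may take $Q_{e'}=O\big((M/m)^{1-e'/e}q^{e'/e}\big)$ for $e'<e$ and $Q_{e'}=O(q)$ for $e\le e'<d-k$.
\end{theorem}

For these values and $s=2$, the bound of Corollary \ref{co:Codim} is $O(m^\eps M)$ whenever $M\ge T_{k,d}(m,n)$. So the corollary is tight, up to $m^\eps$, in the same sense as the Guth--Katz bound.

\parag{What remains open.}
We were not able to remove the $\eps$ from Theorem \ref{th:Main} when $k\ge2$. (For real hypersurfaces this was done by Walsh \cite{W20}.)
We do not claim tightness for $s>2$, for every choice of the concentration parameters, or for the terms $M_\sigma$ with $k_u<k$.
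Our proofs use ultrapowers and give no explicit value of $c$.

\parag{The method and its sources.}
The proof of Theorem \ref{th:Main} is by induction on the dimension, where the dimension is lowered by a generic slice.
Slicing was used in this way by Guth and Zahl \cite{GZ17}. They observed that it requires working over $\CC$, and that the lack of a complex partitioning theorem blocked their induction.
We prove such a theorem in Section \ref{sec:Partition}. It uses Forster's isotropic position \cite{Forster}, which was applied to other incidence questions in \cite{DSW,KL}.
We keep track of exponents with Hrushovski's coarse dimension \cite{Hru}, as Bays and Breuillard do in \cite{BB21}.
The proof of Theorem \ref{th:Curves} adapts the gap argument of Ein, K\"uchle, and Lazarsfeld \cite{EKL}.

\section{Preliminaries}\label{sec:Prelim}

As in \cite{DS}, a variety has degree at most $D$ if it is the common zero set of polynomials of degree at most $D$. (Theorem \ref{th:Known}(b) uses the usual degree. Each notion is bounded in terms of the other.)
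The dimension of a real variety equals that of its complex Zariski closure, over any real closed field \cite{BCR}.
We use the following two standard results.

\begin{lemma}[K\H ov\'ari, S\'os, and Tur\'an; see \cite{Mat}]\label{le:KST}
With no $K_{s,t}$ in the incidence graph, $I(\pts,\vars)=O(mn^{1-1/s}+n)$.
\end{lemma}

\begin{lemma}[see \cite{Chardin}]\label{le:Hilbert}
Let $V\subseteq\CC^d$ have dimension $k$ and degree at most $D$, and let $r\ge1$. The restrictions to $V$ of the polynomials of degree at most $r$ form a space of dimension at least $\binom{r+k}{k}$ and at most $O_{d,D}(r^k)$.
\end{lemma}

Real polynomial partitioning is needed only in Section \ref{sec:Curves}, in the following form.

\begin{lemma}\label{le:RealCells}
Let $U\subseteq\RR^d$ be an irreducible variety of dimension $j$ and degree at most $D$. Consider $m$ points and $n$ curves of degree at most $D$ in $U$, with no $K_{s,t}$. For every $r\ge1$ there is a polynomial $f$ of degree $O(r)$, not vanishing identically on $U$, such that the points with $f\ne0$ have $O\big(m(n/r^{j-1})^{1-1/s}+nr\big)$ incidences.
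\end{lemma}
\begin{proof}
By \cite{FPSSZ}, we can choose $f$ so that each connected component of $U\cap\{f\neq0\}$ contains at most $m/r^j$ points. By \cite{BaBa}, each curve meets $O(r)$ components. Apply Lemma \ref{le:KST} in each component and sum with H\"older's inequality.
\end{proof}

\parag{Ultrapowers.}
Let $H$ consist of the complex numbers, the finite sets of these, the finite sets of objects obtained so far, and so on.
We equip $H$ with membership, the field operations, complex conjugation, and a well-ordering.
Tuples, polynomials, partitions of finite sets, and varieties (through a canonical list of equations) are elements of $H$, and cardinalities can be compared by first-order formulas.

Let $H^*$ be the ultrapower of $H$ by a non-principal ultrafilter on $\mathbb N$, and let $\KK\subset H^*$ be the ultrapower of $\CC$.
By \L o\'s's theorem, first-order statements pass between $H$ and $H^*$. Moreover, $H^*$ is \emph{saturated}: countably many definable sets with the finite intersection property have a common element.
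A \emph{pseudofinite} set is an ultraproduct of finite sets.
A variety in $\KK^d$ always has ordinary finite degree. For varieties of bounded degree, dimension and irreducibility are first-order properties.

In each application we add a constant to the language, which names a sequence of counterexamples. ``Definable'' with no mention of parameters refers to this language.
An element $b$ is \emph{definable from} $a$ if it is the unique solution of a formula with parameter $a$.
Because of the well-ordering, every nonempty set definable from $a$ has an element definable from $a$. If the set is finite then all of its elements are definable from $a$.
Two elements have the same \emph{type} over $a$ if they satisfy the same formulas with parameter $a$. We write $ab$ for the pair $(a,b)$.

The elements of $\KK$ definable from $a$ form an algebraically closed field $\KK_a$.
For $p\in\KK^d$, let $\loc(p/a)$ be the smallest variety defined over $\KK_a$ that contains $p$. It is irreducible, and we denote its dimension by $\dim(p/a)$.
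The Zariski closure of a set definable from $a$ is definable from $a$, since it is cut out by the polynomials of some fixed degree that vanish on the set. Hence:
\begin{equation}\label{eq:Dense}
\text{if $X\ni p$ is definable from $a$, then $X\cap\loc(p/a)$ is Zariski dense in $\loc(p/a)$.}
\end{equation}

By saturation, a nonempty definable pseudofinite set $X$ has an element that lies in no definable set $X'$ with $|X'|/|X|$ infinitesimal. We call such an element \emph{typical}.

\parag{Coarse dimension.}
Fix a definable infinite integer $\nu$, and let $\lg x$ be the standard part of $\log x/\log\nu$. Set
\[ \delta(b/a)=\inf\{\lg|X|:\ X\ni b\text{ is pseudofinite and definable from }a\}. \]
We omit $a$ when there is no parameter, and we say that $b$ is \emph{small} if $\delta(b)<\infty$.
A typical element $b$ of $X$ has $\delta(b)=\lg|X|$.
Adding parameters cannot increase $\delta$ or $\dim$. If $b$ is definable from $a$ then $\delta(b/a)=0$. In particular, $\dim(p/a)=0$ implies $\delta(p/a)=0$.
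Since cardinalities can be compared definably, we have the following two properties (see \cite[Section 2]{Hru} or \cite[Section 2]{BB21}).
\begin{itemize}
\item \emph{Additivity:} $\delta(bb'/a)=\delta(b/ab')+\delta(b'/a)$.
\item \emph{Extension:} given $a,b,v$, there is $b'$ with the type of $b$ over $a$ such that $\delta(b'/av)=\delta(b/a)$.
\end{itemize}
For small $v$ and $w$, set $\iota(v;w/a)=\delta(v/a)+\delta(w/a)-\delta(vw/a)\ge0$. We say that $v$ and $w$ are \emph{independent} over $a$ if $\iota(v;w/a)=0$.
One may think of $\delta$ as a normalized conditional entropy and of $\iota$ as mutual information.

\section{Partitioning in $\CC^d$}\label{sec:Partition}

A complex hypersurface does not separate $\CC^d$, so we form cells from the balls of a suitable metric.

\begin{theorem}\label{th:Partition}
Let $W\subseteq\CC^d$ be an irreducible variety of dimension $d'\ge1$ and degree at most $D$. Let $X\subset W$ be finite, let $T\ge1$, and let $\eps>0$. Then $X$ can be partitioned into cells such that:

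(a) Each cell has at most $|X|/T^{d'}$ points, or lies in a variety of dimension smaller than $d'$ and degree $O_{d,D,\eps}(1)$.

(b) Each variety of dimension $k$ and degree at most $D$ meets $O_{d,D,\eps}(T^{k+\eps})$ cells.
\end{theorem}
\begin{proof}
Let $r$ be a large integer. Until $r$ is chosen, implicit constants depend only on $d$ and $D$.
Let $\psi:W\to\CC^h\setminus\{0\}$ be given by a basis of the polynomials of degree at most $r$ on $W$. By Lemma \ref{le:Hilbert}, $h=\Theta(r^{d'})$.
Say that a nonempty $X'\subseteq X$ is \emph{spread} if each nonzero element of this space vanishes at fewer than $|X'|/h$ points of $X'$.

\parag{A metric for a spread set.}
Let $X'$ be spread, and let $\theta<1/h$ be the largest fraction of the vectors $\psi(x)$, $x\in X'$, that lie in a linear hyperplane.
By compactness, there is $0<\kappa\le\min_{x\in X'}\|\psi(x)\|$ such that every unit vector $v$ satisfies $|\langle\psi(x),v\rangle|\ge\kappa$ for at least $(1-\theta)|X'|$ points $x\in X'$.
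If $g\in\mathrm{SL}_h(\CC)$ has largest singular value $\lambda$, then its smallest singular value is at least $\lambda^{1-h}$. So the average of $\log\|g\psi(x)\|$ over $X'$ is at least $(1-\theta h)\log\lambda+\log\kappa$.
This average therefore attains its minimum at some $g$.

For $x\in W$, set $u_x=g\psi(x)/\|g\psi(x)\|$. Differentiating at the minimum in the direction of each traceless Hermitian matrix gives Forster's identity
\[ \sum_{x\in X'}u_xu_x^*=\frac{|X'|}{h}\,\mathrm{Id}. \]
Define the distance between $x,y\in W$ as $(1-|\langle u_x,u_y\rangle|^2)^{1/2}$. It satisfies the triangle inequality, being proportional to the Frobenius norm of $u_xu_x^*-u_yu_y^*$.
By the identity, every ball of radius $1/2$ contains at most $2|X'|/h$ points of $X'$.

Let $V$ have dimension $k$ and degree at most $D$, and let $x_1,\ldots,x_N\in V\cap W$ have mutual distances larger than $1/6$.
For some $b=O(\log 2N)$, the Gram matrix of the tensor powers $u_{x_i}^{\otimes b}$ is strictly diagonally dominant, so these vectors are linearly independent.
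Up to scaling each vector, their coordinates are the values at $x_i$ of fixed polynomials of degree at most $rb$.
Lemma \ref{le:Hilbert} gives $N=O((r\log2N)^k)$, so $N=O(r^k\log^kr)$.
Thus $V\cap W$ is covered by $O(r^k\log^kr)$ balls of radius $1/6$.

In particular, $W$ is covered by $N_0=O(r^{d'}\log^{d'}r)$ such balls. Assign each point of $X'$ to one ball that contains it, and keep as \emph{cells} the classes with at least $|X'|/(2N_0)$ points.
The cells cover at least half of $X'$, and each has at most $2|X'|/h$ points.
The cells that meet a ball of radius $1/6$ lie in the concentric ball of radius $1/2$, so there are at most $4N_0/h=O(\log^{d'}r)$ of them.
Hence $V$ meets $O(r^k\log^{2d}r)$ cells.

\parag{One round.}
Start with $X'=X$, and repeat the following while $|X'|>|X|/r^{d'}$.
If $X'$ is spread, remove the above cells from it. This happens $O(\log r)$ times.
Otherwise, remove at least $|X'|/h$ points that lie on a proper subvariety of $W$ cut out by a polynomial of degree at most $r$. This happens $O(h\log r)$ times.
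All points removed in the second way form one \emph{exceptional} cell, which lies in a variety of dimension smaller than $d'$ and degree $O_r(1)$. The final set $X'$ is one more cell.
For some $A=A(d,D)$, each non-exceptional cell has at most $|X|(A/r)^{d'}$ points, and $V$ meets at most $Ar^k\log^{2d+1}r$ cells.

\parag{Iterating.}
Set $S=r/A$, and fix $r$ so large that $S\ge2$ and $Ar^k\log^{2d+1}r\le S^{k+\eps}$ for all $0\le k\le d$.
Perform $\lceil\log_ST\rceil$ rounds, each time subdividing every non-exceptional cell. This gives (a). The variety $V$ meets at most $S^{i(k+\eps)}$ of the cells created in round $i$, which gives (b).
\end{proof}

\section{The excess inequality}\label{sec:Excess}

In this section and the next, all points and parameters are small elements of $H^*$.
For $p\in\KK^d$ and a real number $\ell\ge0$, define the \emph{excess} and the \emph{maximal excess} as
\[ \varphi_\ell(p/a)=\delta(p/a)-\ell\dim(p/a),\qquad \Phi_\ell(p/a)=\sup_y\varphi_\ell(p/ay). \]
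Informally, the excess compares the number of points on a variety with the size of a grid of the same dimension and side length $\nu^\ell$.
Directly from the definition, for $0\le\eta\le\ell$,
\begin{equation}\label{eq:Basic}
\Phi_0(p/a)=\delta(p/a),\quad 0\le\Phi_\ell(p/ab)\le\Phi_\ell(p/a),\quad \Phi_{\ell-\eta}(p/a)\le\Phi_\ell(p/a)+\eta\dim(p/a).
\end{equation}
By saturation, $\Phi_\ell(p/a)$ depends only on the type of $(p,a)$.
We say that $y$ is \emph{$\eps$-optimal} for $\Phi_\ell(p/a)$ if $\varphi_\ell(p/ay)\ge\Phi_\ell(p/a)-\eps$.
This depends only on the type of $y$ over $ap$. By the extension property, we can choose an $\eps$-optimal $y$ that is independent over $ap$ of any given element.

We first translate Theorem \ref{th:Partition} to this language.

\begin{lemma}\label{le:Cell}
Consider $p,a,v,w$, real numbers $0\le\ell'\le\ell$, and $\eps>0$. There is an element $z$, definable from $ap$, such that:

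(a) $\varphi_{\ell'}(p/azv)\ge\varphi_\ell(p/av)-\eps$, and likewise for $w$.

(b) If $y$ is $\eps$-optimal for $\Phi_{\ell'}(p/az)$ and $\dim(p/azy)=\dim(p/a)$, then $\Phi_{\ell'}(p/az)\le\Phi_\ell(p/a)+2\eps$.
\end{lemma}
\begin{proof}
Set $W=\loc(p/a)$, $d'=\dim W$, and $\eta=\ell-\ell'$. We may assume that $d'\ge1$.
Let $\eps'$ be a positive rational that is small in terms of $\eps,\ell,d$, and let $\eta'$ be a positive rational within $\eps'$ of $\eta$.
Take $X\subseteq W$ definable from $a$, with $p\in X$ and $\lg|X|\le\delta(p/a)+\eps'$.
Apply Theorem \ref{th:Partition} with $\eps'$, with $T=\lceil\nu^{\eta'}\rceil$, and with $D$ larger than the degrees of $W$, $\loc(p/av)$, and $\loc(p/aw)$.
We may choose the partition to be definable from $a$. Let $z$ be the cell that contains $p$.

The cell $z$ meets $\loc(p/av)$, so $\delta(z/av)\le\eta\dim(p/av)+\eps$. Since $\delta(p/azv)=\delta(p/av)-\delta(z/av)$, we obtain (a).
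In (b) we have $\dim(p/az)=d'$, so $z$ does not lie in a variety of smaller dimension and bounded degree. Hence $\delta(p/az)\le\lg|z|\le\delta(p/a)-\eta d'+\eps$, and
\[ \Phi_{\ell'}(p/az)\le\delta(p/az)-\ell'd'+\eps\le\varphi_\ell(p/a)+2\eps. \qedhere \]
\end{proof}

The following inequality is the heart of the proof of Theorem \ref{th:Main}. Roughly, it says that two independent varieties through $p$ force a variety whose excess is the sum of their excesses, minus the excess of their intersection.

\begin{theorem}\label{th:Super}
For all $p,a,v,w$ and $\ell\ge0$,
\[ \varphi_\ell(p/av)+\varphi_\ell(p/aw)\le\Phi_\ell(p/a)+\varphi_\ell(p/avw)+\iota(v;w/ap). \]
\end{theorem}
\begin{proof}
Let $\Delta_\ell(p;v,w/a)$ be the left side minus the right side. By additivity,
\begin{equation}\label{eq:Defect}
\Delta_\ell(p;v,w/a)=\delta(p/a)-\Phi_\ell(p/a)-\iota(v;w/a)-\ell\big(\dim(p/av)+\dim(p/aw)-\dim(p/avw)\big).
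\end{equation}
In particular $\Delta_\ell\le\ell\dim(p/a)$, which settles the cases $\ell=0$ and $\dim(p/a)=0$.
We use induction on $d'=\dim(p/a)$. Set $j=\dim(p/avw)$.

\parag{The case $j\ge1$: slicing.}
Set $Z=\loc(p/avw)$. The coefficients of the equations of $Z$, $\loc(p/a)$, $\loc(p/av)$, and $\loc(p/aw)$ are small, so they lie in a definable pseudofinite set, the ultraproduct of sets $B_i\subset\CC$.
Let $F$ be the ultraproduct of the algebraic closures of the fields $\mathbb Q(B_i)$. It is a definable algebraically closed subfield of $\KK$.
Since $\CC$ has infinite transcendence degree over each $\mathbb Q(B_i)$, there is a definable $\xi\in\KK^j$ whose coordinates are algebraically independent over $F$.

Let $\pi:\KK^d\to\KK^j$ be a coordinate projection that is dominant on $Z$. Then $\xi\in\pi(Z)$. Choose $x\in Z\cap\pi^{-1}(\xi)$ that is definable from $avw$.
This point has transcendence degree $j$ over $F$, so every variety defined over $F$ that contains $x$ also contains $Z$.
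The fiber over $\xi$ of a variety defined over $F$ has codimension at least $j$ in that variety. Therefore
\begin{equation}\label{eq:Down}
\dim(x/b)\le\dim(p/b)-j\qquad\text{for } b=a,\ av,\ aw,\ avw.
\end{equation}
We claim that, in the other direction,
\begin{equation}\label{eq:Up}
\dim(p/ay)\le\dim(x/ay)+j\qquad\text{for every }y.
\end{equation}
The coordinates of $x$ satisfy nonzero polynomial equations over $F[\xi]$, of total degree at most some $D_0$. The points with this property form a definable set.
By \eqref{eq:Dense}, such points are dense in $Y'=\loc(x/ay)$, so $Y'$ is defined over the algebraic closure of $F(\xi)$.
Hence the smallest variety $Y\supseteq Y'$ that is defined over $F$ has dimension at most $\dim Y'+j$.
Since $F$ is definable, $Y$ is definable from $ay$. Since $x\in Y$, we have $p\in Z\subseteq Y$. This proves \eqref{eq:Up}.

Let $y$ be $\eps$-optimal for $\Phi_\ell(x/a)$ and independent of $p$ over $ax$. Then
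\[ \delta(p/a)-\delta(p/ay)=\delta(y/a)-\delta(y/ap)\le\delta(y/a)-\delta(y/apx)=\delta(x/a)-\delta(x/ay). \]
Combining this with \eqref{eq:Up} and letting $\eps\to0$ gives $\delta(p/a)-\Phi_\ell(p/a)\le\delta(x/a)-\Phi_\ell(x/a)+\ell j$.
By \eqref{eq:Defect} and \eqref{eq:Down}, we get $\Delta_\ell(p;v,w/a)\le\Delta_\ell(x;v,w/a)$. The right side is at most zero by the induction hypothesis.

\parag{The case $j=0$: partitioning.}
Let $\mu\le d'$ be the supremum of $\Delta_\ell/\ell$ over all instances with $\ell>0$ and $\dim(p/a)\le d'$. Assume for contradiction that $\mu>0$.
Consider an instance with $\ell>0$, $\dim(p/a)=d'$, and $j=0$. Write
\[ \Delta=\Delta_\ell(p;v,w/a)=\alpha_v+\alpha_w-\iota-\Phi_\ell(p/a), \]
where $\alpha_v=\varphi_\ell(p/av)$, $\alpha_w=\varphi_\ell(p/aw)$, and $\iota=\iota(v;w/ap)$.
Set $\ell'=(1-\frac{\mu}{2d'})\ell\ge\ell/2$.
We show that $\Delta\le\mu\ell'+4\eps$ for every $\eps>0$. All other instances have $\Delta_\ell\le0$, so this contradicts the definition of $\mu$.

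Take $z$ from Lemma \ref{le:Cell}. Let $y$ be $\eps$-optimal for $\Phi_{\ell'}(p/az)$ and independent of $vw$ over $ap$. Set $b=azy$.
Since $\iota(v;y/azp)=0$, Lemma \ref{le:Cell}(a) gives
\begin{equation}\label{eq:Survive}
\varphi_{\ell'}(p/bv)\ge\alpha_v-2\eps-\Delta_{\ell'}(p;v,y/az).
\end{equation}
Here $\Delta_{\ell'}(p;v,y/az)$ is at most $\mu\ell'$, and by the slicing case it is at most zero when $\dim(p/bv)\ge1$. The same holds for $w$. There are three possibilities.

First, suppose that $\dim(p/bv)=0$. Then \eqref{eq:Survive} gives $\alpha_v\le\mu\ell'+2\eps$. Since $\Phi_\ell(p/a)\ge\alpha_w$, we have $\Delta\le\alpha_v$, as required. The case $\dim(p/bw)=0$ is symmetric.

Next, suppose that both dimensions are positive and that $\dim(p/b)<d'$.
We have $\iota(v;w/bp)=\iota$ and $\varphi_{\ell'}(p/bvw)=0$. By \eqref{eq:Survive}, the induction hypothesis over $b$, and \eqref{eq:Basic},
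\[ \alpha_v+\alpha_w-\iota-4\eps\le\Phi_{\ell'}(p/b)\le\Phi_\ell(p/a)+(\ell-\ell')d'. \]
Thus $\Delta\le\mu\ell/2+4\eps\le\mu\ell'+4\eps$.

Finally, suppose that $\dim(p/b)=d'$. The two parts of Lemma \ref{le:Cell} give
$\Delta\le\Delta_{\ell'}(p;v,w/az)+4\eps\le\mu\ell'+4\eps$.
\end{proof}

We use Theorem \ref{th:Super} through the following special case. If $y$ is $\eps$-optimal for $\Phi_\ell(p/a)$ and independent of $v$ over $ap$, then
\begin{equation}\label{eq:Optimal}
\varphi_\ell(p/avy)\ge\varphi_\ell(p/av)-\eps.
\end{equation}
It lets us control the size of the cells even when they fall into lower-dimensional varieties.

\begin{lemma}\label{le:Efficient}
For all $p,v$, $\ell\ge0$, and $\eps>0$, there is an element $b$, independent of $v$ over $p$, such that $\delta(p/b)\le\Phi_\ell(p)+\eps$ and $\delta(p/bv)\ge\varphi_\ell(p/v)-\eps$.
\end{lemma}
\begin{proof}
Choose $N$ with $d^2\ell/N\le\eps/2$, and set $\eps'=\eps/(4N)$ and $\ell_i=(1-i/N)\ell$. Let $b_0$ be empty.
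Given $b_i$, apply Lemma \ref{le:Cell} over $b_i$ with $\ell_i,\ell_{i+1},\eps'$ to obtain $z_i$. Let $y_i$ be $\eps'$-optimal for $\Phi_{\ell_{i+1}}(p/b_iz_i)$ and independent of $v$ over $b_ip$. Set $b_{i+1}=b_iz_iy_i$. Then $b=b_N$ is independent of $v$ over $p$.

By Lemma \ref{le:Cell}(a) and \eqref{eq:Optimal}, each step decreases $\varphi_{\ell_i}(p/b_iv)$ by at most $2\eps'$.
By Lemma \ref{le:Cell}(b), a step that preserves $\dim(p/b_i)$ increases $\Phi_{\ell_i}(p/b_i)$ by at most $2\eps'$.
There are at most $d$ other steps, and by \eqref{eq:Basic} each increases it by at most $d\ell/N$.
Since $\ell_N=0$, the lemma follows.
\end{proof}

\section{Upper bounds in $\RR^d$ and $\CC^d$}\label{sec:Upper}

We now prove our main result, which we recall in brief.
\vspace{2mm}

\noindent{\bf Theorem \ref{th:Main}.} \emph{If the incidence graph contains no $K_{s,t}$ and $\vars$ has concentration at most $q_{k',d'}$ up to a sufficiently large degree $c$, then $I(\pts,\vars)=O\big(m^\eps\sum_{\sigma\text{ convex}}M_\sigma+m+n\big)$.}

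\begin{proof}
Assume that the theorem fails for some $k,d,s,t,D,\eps$. Then for every $i$ there is a configuration that satisfies the assumptions with $c=i$ and has more than $i(m^\eps\sum M_\sigma+m+n)$ incidences.
Along this sequence $m\to\infty$, and Lemma \ref{le:KST} gives $n=O(m^s)$, so $T_{k,d}(m,n)=\Omega(n)$.
We pass to $H^*$, keep the notation $\pts,\vars,m,n,q_{k',d'}$, and set $\nu=m$ and $I=I(\pts,\vars)$.
The concentration bounds now hold for varieties of every finite degree. It suffices to find a convex $\sigma$ with $\lg I\le\lg M_\sigma$.

Let $(p,V)$ be a typical incidence. By additivity,
\begin{equation}\label{eq:Degrees}
\rho:=\delta(V/p)\ge\lg(I/m),\qquad \kappa:=\delta(p/V)\ge\lg(I/n)\ge\eps.
\end{equation}
Since $I/m$ is infinite, $V$ is not definable from $p$. By saturation, infinitely many varieties of $\vars$ have the type of $V$ over $p$.

Set $f(\ell)=\Phi_\ell(p)$ and $g(\ell)=\Phi_\ell(p/V)\le f(\ell)$.
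Grouping the parameters $y$ by the dimension that they give shows that $f$ and $g$ are maxima of finitely many linear functions, with distinct slopes in $\{0,-1,\ldots,-d\}$.
We have $g(0)=\kappa>0$ and $g(\kappa)=0$. Let $\ell^*$ be the first zero of $g$.

\parag{Using the absence of $K_{s,t}$.}
We claim that
\begin{equation}\label{eq:Gap}
f(\ell)-g(\ell)\ge\frac{\rho}{s-1}\qquad\text{for }0\le\ell\le\ell^*.
\end{equation}
By continuity we may assume that $g(\ell)>0$. Let $0<\eta<g(\ell)/2$, and let $w$ be $\eta$-optimal for $\Phi_\ell(p/V)$.
Lemma \ref{le:Efficient} with $v=Vw$ gives $b$ with
\[ \delta(V/bp)=\rho,\qquad\delta(p/b)\le f(\ell)+\eta,\qquad\delta(p/bV)\ge g(\ell)-2\eta>0. \]
Take $p_1,\ldots,p_s$ with the type of $p$ over $bV$, each independent of the preceding ones over $bV$.
These are distinct points of $\pts\cap V$. Fewer than $t$ varieties of $\vars$ contain them, so $V$ is definable from them. Hence
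\[ \delta(V/b)+s\,\delta(p/bV)=\delta(p_1\cdots p_s/b)\le s\,\delta(p/b). \]
Subtracting the identity $\delta(V/b)+\delta(p/bV)=\delta(p/b)+\rho$ gives $\rho\le(s-1)(f(\ell)-g(\ell)+3\eta)$. This proves \eqref{eq:Gap}.

\parag{Finding concentrated varieties.}
Remove from $(0,\ell^*)$ the breakpoints of $f$ and $g$. Let $J$ be one of the remaining open intervals, and let $-d_J$ and $-k'_J$ be the slopes of $f$ and $g$ on $J$. Note that $k'_J\ge1$.
Fix $\ell\in J$. When $\eta$ is small, every $2\eta$-optimal parameter for $f(\ell)$ gives dimension $d_J$, and every such parameter for $g(\ell)$ gives dimension $k'_J$.

Take distinct $V_1,\ldots,V_t$ with the type of $V$ over $p$, and let $w_i$ be $\eta$-optimal for $\Phi_\ell(p/V_i)=g(\ell)$.
Let $y$ be $\eta$-optimal for $\Phi_\ell(p)$ and independent of $V_1w_1\cdots V_tw_t$ over $p$.
The irreducible variety $Y=\loc(p/y)$ has dimension $d_J$. In the real case, its real points form a real variety of the same dimension, by \eqref{eq:Dense}.
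Since $\delta(p/y)\ge f(\ell)-\eta>0$, the set $\pts\cap Y$ is infinite, so some $V_i$ does not contain it.
Thus $k_J=\dim(V_i\cap Y)$ is smaller than $d_J$. Set $e_J=d_J-k_J\ge1$.

By \eqref{eq:Optimal}, the parameter $w_iy$ is $2\eta$-optimal for $\Phi_\ell(p/V_i)$. Therefore
\[ k'_J=\dim(p/V_iw_iy)\le\dim(p/V_iy)\le k_J\le k. \]
In particular $\delta(p/V_iy)\le g(\ell)+\ell k_J$. Writing $h(\ell)=f(\ell)-g(\ell)+\rho$, we obtain
\[ \delta(V_i/y)=\delta(p/y)+\rho-\delta(p/V_iy)\ge h(\ell)+\ell e_J-\eta. \]
The varieties of $\vars$ that meet $Y$ in dimension $k_J$ form a set that is definable from $y$ and contains $V_i$.
We let $\eta\to0$ along a sequence on which $k_J$ is constant, and conclude that
\begin{equation}\label{eq:Conc}
\lg q_{k_J,d_J}\ge h(\ell)+\ell e_J\qquad\text{if }(k_J,d_J)\in R_{k,d}.
\end{equation}

On each interval $J$, the slope of $h$ is $k'_J-d_J\le-e_J$. By \eqref{eq:Gap}, $h(\ell^*)\ge\frac{s\rho}{s-1}$. Also $h(0)=\delta(V)\le\lg n$.
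Consider the non-decreasing function
\[ G(x)=\frac{s\rho}{s-1}+\sum_J|J|\min\{e_J,x\}, \]
where $|J|$ is the length of $J$. Bounding the minimum by $x$ to the left of $\ell$ and by $e_J$ to its right gives $G(x)\le h(\ell)+\ell x$ for all $x\ge0$ and $0\le\ell\le\ell^*$. With \eqref{eq:Conc}, this yields
\begin{equation}\label{eq:G}
G(x)\le\lg n\ \text{ for all }x,\qquad G(e_J)\le\lg q_{k_J,d_J}\ \text{ if }(k_J,d_J)\in R_{k,d}.
\end{equation}

\parag{Choosing the sequence.}
Let $\psi$ be the smallest concave non-decreasing function on $[0,\infty)$ with $\psi(0)=0$, $\psi(d-k)\ge k$, and $\psi(e_J)\ge k_J$ for all $J$. It is piecewise linear and equals $k$ on $[d-k,\infty)$.
Set $e_0=d-k$, and let $e_1>\cdots>e_u$ be the breakpoints of $\psi$ in $(0,e_0)$. Set $e_{u+1}=0$, $k_j=\psi(e_j)$, and $d_j=k_j+e_j$.
The slope of $\psi$ on $(e_{j+1},e_j)$ is $\beta_j-1$, where $\beta_j=1/(1-\theta_j)$. These slopes increase with $j$, so $\sigma=((k_0,d_0),\ldots,(k_u,d_u))$ is a convex sequence.
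For $j\ge1$, the pair $(k_j,d_j)$ is in $R_{k,d}$ and is one of the pairs $(k_J,d_J)$. Since $G$ is non-decreasing, \eqref{eq:G} gives $G(e_j)\le\lg n_j$ for all $0\le j\le u$.

With $\beta_{-1}=1$, we have $\psi(x)=\sum_{j=0}^u(\beta_j-\beta_{j-1})\min\{x,e_j\}$. Therefore
\[ \kappa=\sum_J|J|k'_J\le\sum_J|J|\psi(e_J)\le\sum_{j=0}^u(\beta_j-\beta_{j-1})\Big(\lg n_j-\frac{s\rho}{s-1}\Big). \]
On the other hand, $\frac{\alpha_\sigma}{1-\alpha_\sigma}=\frac{s(\beta_u-1)}{s-1}$, so the definition of $M=M_\sigma$ can be rewritten as
\begin{equation}\label{eq:Implicit}
\frac Mn=\prod_{j=0}^u\Big(n_j\,(m/M)^{\frac s{s-1}}\Big)^{\beta_j-\beta_{j-1}}.
\end{equation}
The left side increases with $M$ and the right side decreases. By \eqref{eq:Degrees} and the bound on $\kappa$, we conclude that $\lg I\le\lg M_\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:Codim}]
For a convex sequence, set $e_j=d_j-k_j$. Then $n_j\le Q_{e_j}$ and $\sum_j(\beta_j-\beta_{j-1})e_j=k$.
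So \eqref{eq:Implicit} bounds $M/n$ by a weighted geometric mean of the numbers $\big(Q_e(m/M)^{s/(s-1)}\big)^{k/e}$. Hence $M/n$ is at most one of these numbers, which says that $M$ is at most the corresponding term of the corollary.

When $Q_e=n^{e/(d-k)}$, each term has the form $T_{k,d}(m,n)^\lambda m^{1-\lambda}$ with $0<\lambda\le1$. The last assertion follows by applying the first with a smaller $\eps$.
\end{proof}

\section{Curves}\label{sec:Curves}

In this section we use $H^*$ but not the coarse dimension.
Fix a definable positive integer $r\in H^*$, possibly infinite. An \emph{$r$-polynomial} is an ultraproduct of polynomials whose degree is at most a finite multiple of $r$.
A point $p$ of an irreducible curve $\gamma\subset\KK^d$ is \emph{$r$-generic} on $\gamma$ if it lies in no set of size $O(r)$ that is definable from $\gamma$.
Such a point is a regular point of $\gamma$, and by B\'ezout's theorem:
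\begin{equation}\label{eq:Bezout}
\text{an $r$-polynomial definable from $\gamma$ that vanishes at $p$ also vanishes on $\gamma$.}
\end{equation}

The next lemma replaces the theory of flecnodes and ruled surfaces.

\begin{lemma}\label{le:Leaves}
Let $p$ be $r$-generic on each of the irreducible curves $\gamma_1,\gamma_2$, which may be equal. Let $C$ be the set of elements that are definable from each of $p,\gamma_1,\gamma_2$ separately. Let $Y$ be the smallest variety defined over $\KK_C=\KK\cap C$ that contains $p$.
Then $\gamma_1\cup\gamma_2\subseteq Y$, and every $r$-polynomial in $C$ that vanishes at $p$ also vanishes on $Y$.
\end{lemma}
\begin{proof}
The field $\KK_C$ is algebraically closed, so $Y$ is irreducible. It contains both curves by \eqref{eq:Bezout}.
Set $j=\dim Y$, and assume that the first $j$ coordinates of $p$ are algebraically independent over $\KK_C$.
Suppose that an $r$-polynomial in $C$ vanishes at $p$ but not on $Y$. We find a smaller variety through $p$ that is defined over $\KK_C$.

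Projecting the zero set of this polynomial in $Y$ to the first $j$ coordinates gives a nonzero $r$-polynomial $f(x_1,\ldots,x_j)\in C$ with $f(p)=0$.
Order the partial derivatives of $f$, of all orders, first by order and then lexicographically. By \eqref{eq:Bezout}, the first one that does not vanish on $\gamma_i$ is also the first one that does not vanish at $p$. So its multi-index belongs to $C$.
By removing one differentiation from it, we may assume that $f(p)=0$ and $\nabla f(p)\ne0$.

\parag{Derivations.}
Let $E\subseteq\KK$ be the field of fractions of the values $g(p)$, where $g\in C$ is an $r$-polynomial.
Let $T\subseteq\KK^d$ be the common kernel of the gradients $\nabla g(p)$ of those $g$ that vanish at $p$. This subspace is defined over $E$.
It lies in the tangent space $T_pY$, which projects isomorphically onto the first $j$ coordinates. Because of $f$, we have $e=\dim T\le j-1$.

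Call a derivation $\xi$ of the field $\KK$ \emph{admissible} if $\xi(g(p))=\xi(p)\cdot\nabla g(p)$ for every $r$-polynomial $g\in C$.
In this case $\xi(p)\in T$, and this vector determines $\xi$ on $E$.
By the symmetry of second derivatives, a commutator of admissible derivations is admissible.
Conversely, every vector of $T$ defines a derivation from $E$ to $\KK$ by the above formula, and this derivation extends to $\KK$ since the characteristic is zero.
Let $\xi_1,\ldots,\xi_e$ correspond to the reduced echelon basis of $T$. They map $E$ to itself. They commute on $E$, since their commutators vanish on the pivot coordinates of $p$.

Let $N$ be a large finite integer, and let $A\subset E$ be the $\KK_C$-span of the monomials of degree at most $N$ in the coordinates of $p$.
Let $A^*$ be the $\KK$-vector space of $\KK_C$-linear maps from $A$ to $\KK$, with coordinates given by a basis of $A$. Its dimension is at least $\binom{N+j}{j}$.
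Let $U_a\subseteq A^*$ be spanned by the products of at most $a$ admissible derivations, including the empty product.
By the Leibniz rule, $U_a$ is spanned by the monomials of degree at most $a$ in $\xi_1,\ldots,\xi_e$. So $U_a$ is defined over $E$ and has dimension at most $\binom{a+j-1}{j-1}$.

Each $y\in Y$ gives an element of $A^*$, namely $g(p)\mapsto g(y)$, and these elements span $A^*$.
For a subspace $U\subseteq A^*$, let $Z(U)$ be the variety of points $y\in Y$ whose element lies in $U$. Then $p\in Z(U_0)\subseteq Z(U_1)\subseteq\cdots$.

\parag{A gap.}
By Lemma \ref{le:Hilbert}, there is $N'=O(N)$ such that the polynomials of degree at most $N$ on either curve form a space of dimension at most $N'$.
For large $N$ we have $U_{jN'}\ne A^*$, so $Z(U_{jN'})$ has dimension smaller than $j$.
By the pigeonhole principle, there is $a\in\{0,N',\ldots,(j-1)N'\}$ such that $Z(U_a)$ and $Z(U_{a+N'})$ have the same local dimension at $p$.
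Let $B$ be the union of the components of $Z(U_a)$ of this dimension that contain $p$. Since $U_a$ and $p$ are defined over $E$, so is $B$.

Let $\gamma$ be one of the two curves. Take a polynomial vector field $\tau$ of finite degree, definable from $\gamma$, that is tangent to $\gamma$ and nonzero at $p$.
By \eqref{eq:Bezout}, the rule $\partial(g(p))=\tau(p)\cdot\nabla g(p)$ is well defined for all $r$-polynomials $g$ definable from $\gamma$. It extends to an admissible derivation $\partial$ that vanishes on $\KK_\gamma$.
The $\KK_\gamma$-span of $A$ has dimension at most $N'$. So, in $A^*$, some $\partial^i$ with $i\le N'$ is a linear combination of lower powers of $\partial$. By differentiating this relation, so are all higher powers.

We can rewrite $\partial^i$ times a product of $a$ admissible derivations by commuting $\partial$ to the right. The result is a sum of terms, each a product of $a$ admissible derivations times a power of $\partial$.
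Hence the span $U$ of all $\partial^i\circ\lambda$, with $i\ge0$ and $\lambda\in U_a$, satisfies
\[ U_a\subseteq U\subseteq U_{a+N'}. \]
By the choice of $a$, every component of $B$ is a component of $Z(U)$.
The space $U$ is preserved by applying $\partial$ to the coordinates, so its reduced echelon basis has entries in the algebraically closed field $\ker\partial$. Thus $B$ is defined over $\ker\partial$.

The smallest field of definition of $B$ is therefore contained in $E\cap\ker\partial$.
Consider an element $g(p)/h(p)$ of this field, where $g,h\in C$ are $r$-polynomials. It is definable from $p$. The $r$-polynomial $\tau\cdot(h\nabla g-g\nabla h)$ vanishes at $p$, and so also on $\gamma$. That is, $g/h$ is constant on $\gamma$, and the element is definable from $\gamma$.
This holds for both curves, so $B$ is defined over $\KK_C$. Since $p\in B\subsetneq Y$, we have a contradiction.
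\end{proof}

\noindent{\bf Theorem \ref{th:Curves}.} \emph{Assume that at most $q_j$ of the curves lie in any $j$-dimensional variety of degree at most $c$. (a) In $\RR^d$, with no $K_{s,t}$, the bound \eqref{eq:Curves} holds. (b) In $\RR^d$ and in $\CC^d$, there are $O\big(n\sum_{j=2}^d q_j^{1/(j-1)}\big)$ two-rich points.}

\begin{proof}
As in Section \ref{sec:Upper}, we pass from a sequence of counterexamples to $H^*$. Then the concentration bounds hold in every finite degree, and the asserted bound is exceeded by an infinite factor.
We apply Lemma \ref{le:Leaves} to a real curve through its Zariski closure, which is irreducible. In the real case, the real points of $Y$ are dense in $Y$ by \eqref{eq:Dense}, so they form an irreducible real variety of the same dimension.

(a) Let $M$ be the expression inside the $O(\cdot)$ in \eqref{eq:Curves}, and set $r=\lceil M/n\rceil$. Comparing $M$ with its $j$-th term shows that $m(q_j/r^{j-1})^{1-1/s}\le M$ for all $2\le j\le d$.
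Let $(p,\gamma)$ be a typical incidence. It lies in no definable set of size $O(M)$, so $p$ is $r$-generic on $\gamma$, and $\gamma$ is not definable from $p$.
Apply Lemma \ref{le:Leaves} with $\gamma_1=\gamma_2=\gamma$. Since $Y$ is definable from $p$ and contains $\gamma$, its dimension $j$ is at least two.
Write $Y=F_1(p)=F_2(\gamma)$ with definable functions $F_1,F_2$.

Consider the irreducible varieties $Y'$ with the dimension and degree of $Y$ whose real points also have dimension $j$.
To each such $Y'$, assign the points $p'\in\pts\cap Y'$ with $F_1(p')=Y'$ and the curves $\gamma'\subseteq Y'$ of $\vars$ with $F_2(\gamma')=Y'$.
No point or curve is assigned twice, and each $Y'$ receives at most $q_j$ curves.
Let $f_{Y'}$ be the polynomial that Lemma \ref{le:RealCells} gives for these points and curves, chosen definably from $Y'$.
Consider the incidences $(p',\gamma')$ such that both members are assigned to the same $Y'$ and $f_{Y'}(p')\ne0$. They form a definable set of size
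\[ O\big(m(q_j/r^{j-1})^{1-1/s}+nr\big)=O(M). \]
This set does not contain $(p,\gamma)$, so $f_Y(p)=0$. But $f_Y\in C$ does not vanish on $Y$, contradicting Lemma \ref{le:Leaves}.

(b) Set $r=\big\lceil\sum_jq_j^{1/(j-1)}\big\rceil$. Let $p$ be a typical two-rich point, lying on distinct curves $\gamma_1,\gamma_2\in\vars$. It lies in no definable set of size $O(nr)$, so it is $r$-generic on both curves.
The variety $Y$ of Lemma \ref{le:Leaves} contains both curves, so it has dimension $j\ge2$. It contains at most $q_j\le r^{j-1}$ curves of $\vars$.
By Lemma \ref{le:Hilbert} and linear algebra, some $r$-polynomial vanishes on all of these curves but not on $Y$. We may choose it to be definable from $Y$, contradicting Lemma \ref{le:Leaves}.
\end{proof}

\section{Lower bounds in $\RR^d$}\label{sec:Lower}

The construction combines Elekes's grid \cite{Elekes} with Erd\H os's idea of reducing a moment curve modulo a prime (see \cite{Roth}).
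\vspace{2mm}

\noindent{\bf Theorem \ref{th:Lower}.} \emph{If $M=(m^{2k}n^eq^k)^{1/(2k+e)}\ge\max\{m,n\}$, then there are $O(m)$ points and $O(n)$ $k$-flats in $\RR^d$ with $\Omega(M)$ incidences and no $K_{2,k+1}$. One may take $Q_{e'}=O\big((M/m)^{1-e'/e}q^{e'/e}\big)$ for $e'<e$ and $Q_{e'}=O(q)$ for $e\le e'<d-k$.}

\begin{proof}
Set $\rho=M/m$ and $L=\lceil(M/n)^{1/k}\rceil$, so that $q=\Theta(\rho^2L^e)$. Take a prime $\pi$ with $\pi^e=\Theta(\rho)$, and write $[N]=\{0,\ldots,N-1\}$.
Identify the field $\mathbb F_{\pi^e}$ with $[\pi]^e$ by choosing a basis over $\mathbb F_\pi$. For $a\in\mathbb F_{\pi^e}$, let $A_a$ be the $e\times k$ integer matrix with columns $a,a^2,\ldots,a^k$.
In $\RR^k\times\RR^e$, take the points $[L]^k\times[(k+1)\pi L]^e$ and the flats
\[ \{(x,y):\ y=A_ax+b\},\qquad a\in\mathbb F_{\pi^e},\ b\in[\pi L]^e. \]
There are $\Theta(\rho L^{k+e})$ points and $\Theta(q)$ flats, and each flat contains $L^k$ of the points.

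Suppose that a flat contains two distinct points $(x,y)$ and $(x',y')$ of the grid. Then $x-x'$ is a nonzero multiple of a primitive integer vector $z$, and the two points determine $A_az$.
Reducing modulo $\pi$, they determine $z_1a+\cdots+z_ka^k\in\mathbb F_{\pi^e}$. This polynomial in $a$ is not constant, so there are at most $k$ choices for $a$, and each determines $b$. Thus there is no $K_{2,k+1}$.

Embed this configuration in the first $k+e$ coordinates of $\RR^d$. Take $\lfloor n/q\rfloor$ translates of it by vectors in $\{0\}\times\RR^{d-k}$, such that the last $d-k$ coordinates of all these vectors are algebraically independent.
Different translates lie in disjoint $(k+e)$-flats, so there is still no $K_{2,k+1}$.
We obtain $\Theta(n)$ flats, $\Theta(nL^k/\rho)=\Theta(m)$ points, and $\Theta(nL^k)=\Theta(M)$ incidences.

Finally, let $W$ be a variety of bounded degree and dimension $k'+e'$, where $e'<d-k$.
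For a fixed $a$, our flats are fibers of one linear map $\RR^d\to\RR^{d-k}$, over the points of translates of the grid $[\pi L]^e\times\{0\}$.
The points whose fiber meets $W$ in dimension $k'$ form a semi-algebraic set of bounded complexity and dimension at most $e'$. This set lies in a variety $B$ of bounded degree and dimension at most $e'$.
By the Schwartz--Zippel bound, $B$ contains $O((\pi L)^{\min\{e,e'\}})$ points of each grid.
Points from different grids have algebraically independent coordinates and $B\ne\RR^{d-k}$, so $B$ meets $O(1)$ of the grids.
Summing over $a$, we may take $Q_{e'}=O(\rho(\pi L)^{\min\{e,e'\}})$, which is the asserted value.
\end{proof}

\end{document}
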